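\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{review}[theorem]{Review}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Kind}{K_3^{\mathrm{ind}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
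\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\divi}{\operatorname{div}}

\begin{document}

\title[Towards a Birch-Tate formula for arbitrary tori]
{Towards a Birch-Tate formula for tori\\ over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yamazaki's Birch-Tate conjecture, recently proved by Chen,
concerns tori split by a totally real field.
We extend its statement to all tori over all number fields, and prove part of it.
For $\G_m$ over any number field, we show that the order of the wild kernel
divides the normalized leading term of the zeta function at $s=-1$,
up to a factor $8$.
For a general torus, we prove the $p$-part of the formula
under a condition on $p$-th roots of unity.
The proofs use a Kolyvagin system built from arithmetic manifolds.
\end{abstract}

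\maketitle

\section{Introduction}

For a totally real number field $K$, the formula of Birch and Tate reads
$|\zeta_K(-1)|=|K_2(O_K)|/w_2(K)$, where $w_2(K)=|H^0(K,\Q/\Z(2))|$.
Yamazaki \cite{yama} proposed a version for a torus $T$ over $K$
with cocharacter group $X(T)$.
He defined a subgroup $K^T(O_K)$ of Somekawa's group $K^T(K)=K(K;T,\G_m)$,
put $W^T(K)=H^0(K,X(T)\otimes\Q/\Z(2))$, and conjectured that
\[ |L_K(X(T),-1)|=\frac{|K^T(O_K)|}{|W^T(K)|} \]
when $T$ is split by a totally real field.
Using \cite{wiles}, he proved this up to a power of $2$
for tori which `admit a motivic interpretation'.
Chen \cite{chen} has now proved the conjecture in full,
by means of Kurihara's main conjecture at $2$.

The hypothesis that remains is total reality.
Without it the $L$-function vanishes at $s=-1$,
and we consider its leading coefficient $L_K^*(X(T),-1)$.
A regulator $R^T$ is defined in \S\ref{sect:torus}.

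\begin{conjecture}\label{conj}
For every torus $T$ over a number field $K$, we have
\[ |L^*_K(X(T),-1)|=\frac{|K^T(O_K)|}{|W^T(K)|}\,R^T. \]
\end{conjecture}

\begin{remark}
If $T$ is split by a totally real field, then $R^T=1$.
For $T=\G_m$ the statement is Lichtenbaum's conjecture at $s=-1$,
with the power of $2$ given in \cite[\S 2.1]{bgjry}.
It is shown there to hold for abelian fields,
using the work of Huber-Kings, Burns-Greither and Flach.
\end{remark}

We write $u(T)$ for the left side divided by the right side.
For $\G_m$ over a number field $F$ we write $u(F)$ and $R(F)$.
The following proposition reduces the conjecture to this case.

\begin{proposition}\label{intro:isog}
Every torus $T$ over a number field admits a motivic interpretation,
and $u(T)$ depends only on the isogeny class of $T$.
\end{proposition}

Our first main result has no hypothesis on the field and excludes no prime.
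Let $WK_2(F)$ be the wild kernel, that is,
the common kernel of the Hilbert symbols on $K_2(F)$.

\begin{theorem}\label{main1}
Let $F$ be any number field, with $r_1$ real places, and put
\[ m(F)=2^{-r_1}\,w_2(F)\,|\zeta_F^*(-1)|/R(F). \]
Then $m(F)$ is an integer, and $|WK_2(F)|$ divides $8\,m(F)$.
The factor $8$ can be dropped if $F(\mu_{2^\infty})/F$ is procyclic,
for instance if $\sqrt{-1}\in F$.
\end{theorem}

To compare this with Conjecture \ref{conj}, set
$d(F)=|\mu(F)|^{-1}\prod_p\prod_{v|p}|\mu_{p^\infty}(F_v)|$.
This is an integer, and Moore's exact sequence gives
\begin{equation}\label{moore}
 |K_2(O_F)|=2^{r_1}d(F)|WK_2(F)|,\qquad m(F)=u(F)\,d(F)\,|WK_2(F)|.
\end{equation}
Thus $8\,d(F)\,u(F)$ is always an integer.

Our second main result gives equalities.
Some power of $u(T)$ is rational (Corollary \ref{artin} and Theorem \ref{main1}),
so the valuation $v_p(u(T))$ makes sense.

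\begin{theorem}\label{main2}
Let $T$ be a torus over a number field $K$,
split by a finite Galois extension $L/K$.
\begin{enumerate}
\item
Let $p$ be an odd prime with $[K(\mu_p):K]\le 2$.
If no completion of $L$ above $p$ contains $\mu_p$, then $v_p(u(T))=0$.
\item
If every irreducible constituent of $X(\Res^K_\Q T)\otimes\C$
has dimension one or is fixed pointwise by complex conjugation,
then Conjecture \ref{conj} holds for $T$.
\end{enumerate}
\end{theorem}

For $p=3$ the condition on $K$ is empty.
Hence the $3$-part of Conjecture \ref{conj} holds
whenever the ramification indices of $L/\Q$ above $3$ are odd,
whatever the signature of $L$, its Galois group, or the number of primes above $3$.
Part (2) contains Chen's theorem, and is deduced formally from
\cite{chen}, \cite{bgjry} and Proposition \ref{intro:isog}.
We do not prove Conjecture \ref{conj} in general; see Remark \ref{missing}.

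It is classical that the fundamental class of an arithmetic quotient
of a product of hyperbolic $3$-spaces relates $\zeta_F^*(-1)$ to $K_3$
(see \cite{borel2, zagier}).
For imaginary quadratic fields, the index of such a class is computed in \cite{bgjry}
from the known case of Lichtenbaum's conjecture.
Relations between $K_2$ and the homology of arithmetic $3$-manifolds
are studied in \cite{cv}.
We show that the fundamental class is the first term of a Kolyvagin system,
whose other terms come from $S$-arithmetic groups.
The local cocycles used for this in \S\ref{sect:local}
are tame analogues of those defining automorphic $\mathcal L$-invariants \cite{spiess}.
The argument by auxiliary primes in \S\ref{sect:global} is Kolyvagin's,
as presented in \cite{rubin, mr}.
The reverse divisibility comes from the fixed points of an element of order $p$,
an idea used by Brown \cite{brown} to study the denominator of $\zeta_F(-1)$.

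\subsection{Conventions}
For an abelian group $B$, we denote by $B[n]$, $B[p^\infty]$ and $B/\divi$
its $n$-torsion, its $p$-primary torsion,
and its quotient by the maximal divisible subgroup.
The absolute Galois group of a field $k$ is $G_k$.
Cohomology of schemes is \'etale, and is continuous for $p$-adic coefficients.
Matrix groups are regarded as discrete groups.
We refer to \cite{nsw} for duality theorems and Euler characteristic formulas.

\section{Milnor $K$-group and regulator of a torus}\label{sect:torus}

In this section $T$ is a torus over a number field $K$,
split by a finite Galois extension $L$.
We put $X=X(T)$ and $X_p=X\otimes\Z_p$.
For each infinite place $v$ of $K$ we fix an embedding $\sigma_v:L\to\C$ above $v$.
If $v$ is real, $c_v\in\Gal(L/K)$ is the corresponding complex conjugation.

\subsection{Cohomology in weight two}

\begin{review}\label{rev}
Let $F$ be a number field with $r_2$ complex places.
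\begin{enumerate}
\item
The second Chern class gives an isomorphism
$\Kind(F)\otimes\Z_p\cong H^1(F,\Z_p(2))$ \cite{levine, ms}.
\item
For a non-empty open $U\subset\Spec O_F[1/p]$, there is an isomorphism
of finite groups $K_2(U)[p^\infty]\cong H^2(U,\Z_p(2))$,
compatible with Hilbert symbols \cite{tate}.
\item
Let $\vol:\Kind(\C)\to\R$ be Beilinson's regulator divided by $\sqrt{-1}$.
Its composite with $H_3(\SL_2(\C),\Z)\to\Kind(\C)$ is, up to sign,
the hyperbolic volume class \cite{dupont, dhz}.
Applied at the complex places, it embeds $\Kind(F)$ modulo torsion
as a lattice in $\R^{r_2}$ \cite{borel1, burgos}.
\end{enumerate}
\end{review}

Let $U\subset\Spec O_K[1/p]$ be a non-empty open set on which $X$ is unramified.
Then $H^2(U,X_p(2))$ is finite by (2).
We have $H^1(U,X_p(2))=H^1(K,X_p(2))$,
and the torsion of this group is $W^T(K)[p^\infty]$.
By Poitou-Tate,
\begin{equation}\label{hthree}
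 H^3(U,X_p(2))=\bigoplus_{v\text{ real}}X_p^{c_v=-1}/(1-c_v)X_p .
\end{equation}
The \'etale motivic cohomology group $H^2(T):=H^2(K,X\otimes\Z(2))$ is torsion, and
\[ H^2(T)[p^\infty]=H^1(K,X\otimes\Q_p/\Z_p(2))/\divi=\varinjlim_U H^2(U,X_p(2)). \]

\subsection{Motivic interpretation}
Kahn and Yamazaki \cite{ky} identify $K^T(K)$
with $\Hom(\Z,T\otimes\G_m)$ in Voevodsky's category.
Passing to the \'etale topology, we get a map $h^T:K^T(K)\to H^2(T)$,
given on symbols by cup product and corestriction.
The torus \emph{admits a motivic interpretation} if $h^T$ is bijective.
This holds for quasi-trivial tori \cite[\S 2]{yama}.
The strategy of the next proof is that of Chen \cite[\S 6]{chen}.

\begin{proposition}\label{motivic}
The map $h^T$ is bijective.
\end{proposition}

\begin{proof}
Take a flasque resolution $0\to Q\to P\to T\to 0$ \cite{cts}.
The group \eqref{hthree} vanishes for $Q$,
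so $H^2(Q)\to H^2(P)\to H^2(T)\to 0$ is exact.
Hence $h^T$ is surjective for every torus, and in particular $h^Q$ is surjective.
By a diagram chase, it remains to show that $K^P(K)\to K^T(K)$ is surjective.
Consider a symbol $\{a,b\}_{E/K}$, and let $\delta\in H^1(E,Q)$ be the image of $a$.
By the projection formula, it suffices to write $b$
as a product of norms from extensions of $E$ which kill $\delta$.

Let $\tilde E/E$ be a Galois extension of even degree $g$ splitting $Q$.
Let $\Sigma$ be a non-empty finite set of finite places
outside which $\delta$ is locally trivial.
(At real places $H^1(E_v,Q)=0$, as $Q$ is flasque.)
For $v\in\Sigma$, the element $b$ is a norm from the product of
the unramified extension and a totally ramified extension of $E_v$,
both of degree $g^2$.
By Zariski density it is the norm of a generator of this algebra.
Approximate the characteristic polynomials of these generators
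by a monic polynomial over $E$ with constant term $b$.
By Krasner's lemma, $b$ is then a product of norms from fields $E'$
whose local degrees above $\Sigma$ are all $g^2$.

Restriction to such a field kills the groups $H^1(E_v,Q)$ for $v\in\Sigma$,
and it kills $\Sha^1(E,Q)$.
Indeed, the latter restriction is dual to corestriction on $\Sha^2(E',\hat Q)$,
where $\hat Q$ is the character group.
This group is inflated from $\Gal(\tilde EE'/E')$.
So its elements are restrictions of $g$-torsion classes over $E'\cap\tilde E$,
and $g$ divides $[E':E'\cap\tilde E]$.
The local case is the same, with $H^1(-,\hat Q)$ in place of $\Sha^2$.
Applying the construction twice therefore kills $\delta$.
\end{proof}

By \cite[Definition 4.2]{yama}, $K^T(O_K)[p^\infty]$ consists of
the classes in $H^1(K,X\otimes\Q_p/\Z_p(2))/\divi$
which vanish on the inertia groups $I_v$ for all finite $v\nmid p$.
We thus have an exact sequence
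\begin{multline}\label{tame}
 0\to K^T(O_K)[p^\infty]\to H^2(U,X_p(2))\\
 \to\bigoplus_{v\notin U,\ v\nmid p\infty}
 H^1(I_v,X\otimes\Q_p/\Z_p(2))^{\mathrm{Frob}_v}\to 0 .
\end{multline}
The last map is surjective by Poitou-Tate, since the places above $p$ are omitted.
The group $K^T(O_K)$ is finite \cite[Proposition 4.6]{yama}.

\subsection{Definition of $R^T$}
Let $\Lambda^T\subset(X\otimes\Kind(L)\otimes\Q)^{\Gal(L/K)}$ be the set of elements
whose Chern class lies in the image of $H^1(K,X_p(2))$ for every $p$.
It is a lattice, and $\Lambda^T\otimes\Z_p$ is $H^1(K,X_p(2))$ modulo torsion.
Put $X_v=X$ for complex $v$, and $X_v=(1-c_v)X$ for real $v$.
By Review \ref{rev} (3) for $L$, the maps
$x\otimes\xi\mapsto\pi^{-1}\vol(\sigma_v\xi)\,x$ give an isomorphism
\[ \Lambda^T\otimes\R\cong\bigoplus_{v|\infty}X_v\otimes\R . \]

\begin{definition}
The regulator $R^T$ is the covolume of $\Lambda^T$
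for the measure in which $\bigoplus_v X_v$ has covolume one.
\end{definition}

In particular $R(F)=|\det(\pi^{-1}\vol(\sigma_v\xi_i))|$,
where $(\xi_i)$ is a basis of $\Kind(F)$ modulo torsion.
This is $2^{r_2}$ times the regulator of \cite{bgjry}.
Clearly $u(T\times T')=u(T)u(T')$,
and Shapiro's lemma shows that $u$ is unchanged by Weil restriction.

\subsection{Isogeny}

\begin{proof}[Proof of Proposition \ref{intro:isog}]
The first assertion is Proposition \ref{motivic}.
For the second we follow \cite[Proposition 4.7]{yama}.
It suffices to treat an isogeny $T\to T'$ such that $N=X'/X$ is a $p$-group.
The group $H^1(I_v,X\otimes\Q_p/\Z_p(2))$ is divisible.
So the order of the last term of \eqref{tame} is given by
determinants of $1-\mathrm{Frob}_v$, and is the same for $T$ and $T'$.
Put $h^i=|H^i(U,N(2))|$.
For real $v$, the kernel of the map induced on the $v$-component of \eqref{hthree}
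has order $k_v=[X\cap(1-c_v)X':(1-c_v)X]$.
The long exact sequence of $0\to X_p(2)\to X'_p(2)\to N(2)\to0$ now gives
\[ \frac{u(T)}{u(T')}=\frac{h^0h^2}{h^1}
   \prod_{v\text{ real}}k_v^{-1}\prod_{v|\infty}[X'_v:X_v]. \]
By Tate's formula, $h^0h^2/h^1$ is the product of $|N|^{-1}$ over the complex places
and of $|(1-c_v)N|^{-1}$ over the real places.
On the other hand $[X'_v:X_v]$ is $|N|$ at a complex place,
and $k_v|(1-c_v)N|$ at a real place.
\end{proof}

Artin's induction theorem yields the following.

\begin{corollary}\label{artin}
Some positive power of $u(T)$ is a product of integral powers of the numbers $u(F)$,
with $K\subset F\subset L$.
\end{corollary}

\section{Local field}\label{sect:local}

Put $A=\Z/p^n$.
Let $k$ be a non-archimedean local field of characteristic zero
whose residue field has order $q\equiv1\bmod p^n$.
We fix a primitive $p^n$-th root of unity in $k$ and omit Tate twists.
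The $A$-modules $H^i(k,A)$ are free, and $H^1(k,A)=k^*/p^n$.
We write $\nu\in\Hom(k^*,A)$ for the valuation.

\subsection{Cocycles on the tree}
Let $\cT$ be the Bruhat-Tits tree of $\SL_2(k)$, with set of ends $P=\mathbb P^1(k)$.
A vertex is even if it lies in the orbit of $O_k^2$, and odd otherwise.
An edge $e$ divides $P$ into two parts,
$P_e^+$ on the side of its odd vertex and $P_e^-$ on the other side.
We orient $e$ towards its odd vertex.

Let $V$ be the ring of locally constant functions $P\to A$,
and let $M\subset\Hom(V,A)$ be the module of measures of total mass zero.
Since $q=1$ in $A$, there is a measure $\mu$ with $\mu(P_e^\pm)=1$ for all $e$.
It is $\SL_2(k)$-invariant and has total mass $2$.
We obtain an equivariant map
\begin{equation}\label{theta}
 \theta:V\to M,\quad\theta(\phi)=2\phi\mu-\mu(\phi)\mu,\qquad
 \theta(\phi)(P_e^+)=\int_{P_e^+}\phi\,d\mu-\int_{P_e^-}\phi\,d\mu .
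\end{equation}
Fix a continuous section $\sigma:P\to k^2\setminus0$.
For $\lambda\in\Hom(k^*,A)$, define $\Phi_\lambda:k^2\setminus0\to A$
by $\Phi_\lambda(b\,\sigma(z))=\lambda(b)$, and put
\[ j_\lambda(g)=g\Phi_\lambda-\Phi_\lambda\in V,\qquad
   h_\lambda(g)=j_\lambda(g)\,\mu\qquad(g\in\SL_2(k)). \]
These are $1$-cocycles, and they are linear in $\lambda$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item
The cocycle $h_\lambda$ has values in $M$, and $2h_\lambda=\theta j_\lambda$.
\item
In the equivariant cohomology of $\cT$, the class $\pm j_\nu$ is represented by
the invariant cellular cochain sending $e$ to the characteristic function of $P_e^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $g\mapsto\mu(j_\lambda(g))$ is a homomorphism on the perfect group $\SL_2(k)$.
It is therefore zero, which gives (1).

Represent each vertex $v$ by a lattice $L_v$ whose determinant has valuation $0$ or $1$,
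and put $\Phi_v(x)=\max\{i: x\in\varpi^iL_v\}$ for a uniformizer $\varpi$.
Then $g\Phi_v=\Phi_{gv}$ and $\Phi_v-\Phi_\nu\in V$.
Hence $\pm j_\nu$ is represented by the coboundary of $v\mapsto\Phi_v$.
If $e$ goes from $v$ to $v'$,
then $\Phi_v-\Phi_{v'}$ is the characteristic function of $P_e^-$.
\end{proof}

\subsection{The second Chern class}
Put $\Gamma=\SL_2(k)$.
The standard representation has an \'etale Chern class $c_2\in H^4(\Gamma\times G_k,A)$.
Applying $\lambda$ to its K\"unneth component in $H^3(\Gamma,A)\otimes H^1(k,A)$,
we get a class $x_\lambda\in H^3(\Gamma,A)$.

\begin{proposition}\label{local}
For all $\lambda,\lambda'\in\Hom(k^*,A)$, we have in $H^4(\Gamma,V)$
\[ j_\lambda\cup x_\lambda=0,\qquad
   j_\lambda\cup x_{\lambda'}=-j_{\lambda'}\cup x_\lambda . \]
\end{proposition}

\begin{proof}
Over $\mathbb P^1_k$, the standard representation becomes
an extension of $\mathcal O(1)$ by $\mathcal O(-1)$.
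So $c_2=-c_1^2$ in the equivariant cohomology $H^*_\Gamma(\mathbb P^1_k,A)$,
where $c_1=c_1(\mathcal O(-1))$.

Given a scheme \'etale over $\mathbb P^1_k$, consider its $\bar k$-points lying over $P$.
By the implicit function theorem they form a sheaf on $P$ with an action of $G_k$.
This construction respects finite limits and coverings,
so it defines a $\Gamma$-equivariant morphism of topoi.
As $P$ is profinite, we get a ring homomorphism
\[ H^*_\Gamma(\mathbb P^1_k,A)\to H^*(\Gamma\times G_k,V)=H^*(\Gamma,V)\otimes H^*(k,A). \]
The section $\sigma$ trivializes $\mathcal O(-1)$ over $P$.
Hence the image of $c_1$ is the Kummer coboundary of the cocycle $g\mapsto g\sigma/\sigma$,
which has values in the continuous functions $P\to k^*$.
Its component of bidegree $(1,1)$ is, up to sign, this cocycle modulo $p^n$-th powers,
and $\lambda$ sends it to $\pm j_\lambda$.
Let $\beta\in H^2(\Gamma,V)$ be its component of bidegree $(2,0)$.
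Taking bidegree $(3,1)$ in $c_2=-c_1^2$, we find
$x_\lambda=\pm2\beta\cup j_\lambda$ in $H^3(\Gamma,V)$.
Since $2j_\lambda\cup j_\lambda=0$, the first equality follows.
The second follows by linearity.
\end{proof}

\section{Global field}\label{sect:global}

Until \S\ref{sect:main}, $F$ is a number field with $r\ge1$ complex places,
and $p$ is any prime.
Put $F_\infty=F(\mu_{p^\infty})$ and $\Delta=\Gal(F_\infty/F)$.
By Chebotarev's theorem we can choose a prime $\fl\nmid p$ of $F$,
of residue characteristic $l>2[F:\Q]+1$, such that
\[ v_p(N\fl^2-1)=v_p(w_2(F)). \]
If $p$ is odd, we do so by letting the Frobenius of $\fl$ generate $\Delta$.
Let $\Sigma$ consist of $\fl$ and the places above $p$ and $\infty$.
For a finite set $S$ of primes outside $\Sigma$,
let $U_S$ be the complement of $\Sigma\cup S$ in $\Spec O_F$.

\subsection{An arithmetic manifold}
Let $D$ be the quaternion algebra over $F$ ramified at the real places, at $\fl$,
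and, if parity requires it, at one prime above $p$.
Let $\mathcal O$ be a maximal order and $G=\SL_1(\mathcal O)$.
The group $G(F_\fl)$ has a normal pro-$l$ subgroup $G(F_\fl)_1$
with cyclic quotient of order $N\fl+1$. Set
\[ \Gamma_S=G(O_F[1/S])\cap G(F_\fl)_1 . \]
This group is torsion free, since $D^*$ has no element of order $l$.
It acts freely, properly and cocompactly on the contractible space
$Z_S=(\mathbb H^3)^r\times\prod_{\fq\in S}\cT_\fq$,
where we identify $\mathcal O_\fq$ with $M_2(O_{F_\fq})$.
Put $Y_S=\Gamma_S\backslash Z_S$.
As $r\ge1$, strong approximation holds for $G$.

The space $Y_\emptyset$ is a closed oriented manifold of dimension $3r$.
Let $D_F$ be the discriminant.
Borel's volume formula \cite[\S 7]{borel2} and the functional equation give
\begin{equation}\label{volume}
\begin{gathered}
 \vol(Y_\emptyset)=\frac{|D_F|^{3/2}\zeta_F(2)}{(4\pi^2)^{r_1}(8\pi^2)^{r}}
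   \,(N\fl+1)\prod_v(Nv-1),\\
 |\zeta_F^*(-1)|=\frac{|D_F|^{3/2}\zeta_F(2)}{(2\pi^2)^{r_1}(8\pi^3)^{r}},
\end{gathered}
\end{equation}
where $v$ runs over the finite places ramified in $D$.

Over $U_\emptyset$, the group $G$ is a form of $\SL_2$.
The geometric fibers of $BG$ have no cohomology in degrees $1,2,3$.
So there is a unique class in $H^4(BG,\Z/p^n(2))$
which vanishes on the base point and is $c_2$ on geometric fibers
(cf.\ \cite[\S 1]{deligne}).
Slant product with it defines a map
\[ c:H_3(G(F),\Z/p^n)\to H^1(F,\Z/p^n(2)), \]
which sends the homology of $\Gamma_S$ into $H^1(U_S,\Z/p^n(2))$.
In the limit we get $c:H_3(\Gamma_\emptyset,\Z_p)\to H^1(F,\Z_p(2))$.
Let $\xi_1,\dots,\xi_r$ be a basis of $\Kind(F)$ modulo torsion,
and let $e_1,\dots,e_r$ be their Chern classes.
Choose $y_i\in H^3(\Gamma_\emptyset,\Z_p)$ such that
$c(z)=\sum_i\langle y_i,z\rangle e_i$ modulo torsion.

\begin{lemma}\label{index}
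The number $m(F)$ is rational, and $a:=v_p(m(F))$ equals
$v_p\langle y_1\cdots y_r,[Y_\emptyset]\rangle$. In particular $a\ge0$.
\end{lemma}

\begin{proof}
Let $F'/F$ be a finite Galois extension splitting $D$.
The composite
$H_3(\Gamma_\emptyset,\Q)\to H_3(\SL_2(F'),\Q)\to\Kind(F')\otimes\Q$
does not depend on the splitting.
So it has values in the Galois invariants $\Kind(F)\otimes\Q$.
Followed by the Chern class, it is $\pm c$.
Hence the images of the $y_i$ in $H^3(\Gamma_\emptyset,\Q_p)$ are rational.
By Review \ref{rev} (3), the volume form of the $v$-th factor $\mathbb H^3$
has class $\pm\sum_i\vol(\sigma_v\xi_i)y_i$.
Multiplying over $v$, we get
$\vol(Y_\emptyset)=\pi^rR(F)\,|\langle y_1\cdots y_r,[Y_\emptyset]\rangle|$.
Now use \eqref{volume} and the choice of $\fl$.
\end{proof}

\subsection{Derived classes}
Fix $m>a$ such that $p^m$ kills $K_2(U_\emptyset)[p^\infty]$
and $\mu_{p^\infty}(F_v)$ for all non-complex $v\in\Sigma$.
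Let $n\ge m+a+2$ be sufficiently large, and put
\[ A=\Z/p^n,\qquad H=H^1(F,\Q_p/\Z_p(2))\supset H_S=H^1(U_S,\Q_p/\Z_p(2)). \]
The map $H^1(F,A(2))\to H[p^n]$ is surjective with kernel $H^0(F,\Q_p/\Z_p(2))$.
From now on we regard $c$ as a map $H_3(G(F),A)\to H[p^n]$.
Since $A$ is self-injective, every $f\in\Hom(H[p^n],A)$ defines a class
$x_f=f\circ c\in H^3(G(F),A)$.
The elements $e_j/p^n\in H[p^n]$ span a free $A$-module of rank $r$.
We fix $f_2,\dots,f_r$ with $f_i(e_j/p^n)=\delta_{ij}$.

Call a prime $\fq\notin\Sigma$ \emph{admissible} if $N\fq\equiv1\bmod p^{2n}$.
For such a prime, the localization $H^1(F,A(2))\to F_\fq^*/p^n$ factors through $H[p^n]$.
Thus each $\lambda\in\Hom(F_\fq^*,A)$ gives a map $H[p^n]\to A$, again written $\lambda$,
and $x_\lambda$ is the restriction of the class of \S\ref{sect:local}.
Let $\nu_\fq$ be the valuation,
and fix $\alpha_\fq\in\Hom(F_\fq^*,A)$ which is surjective on units.
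Up to units of $A$, the map $\nu_\fq$ evaluates a class on a generator of tame inertia,
and $\alpha_\fq$ evaluates an unramified class on Frobenius.

Let $S$ be a set of $s$ admissible primes, and put $M_S=\bigotimes_{\fq\in S}M_\fq$.
Triangulate $Y_S$ compatibly with the cells of $\prod\cT_\fq$.
Each simplex of $Z_S$ of top dimension is oriented, and lies over a product of edges $e_\fq$.
Give it as coefficient the linear form on $M_S$ which evaluates a measure on $\prod P^+_{e_\fq}$.
The measures have mass zero,
so their values on the sets $P_e^+$, for the edges $e$ at any one vertex, add up to zero.
We have therefore defined a cycle on $Y_S$ with coefficients in $\Hom(M_S,A)$,
and hence a trace map
\[ \int_S:H^{3r+s}(\Gamma_S,M_S)\to A. \]
(This is a form of Borel-Serre duality \cite{bs}.)
Put $h_S=\prod_{\fq\in S}h_{\alpha_\fq}\in H^s(G(F),M_S)$.

\begin{definition}
Let $z_S\in H_3(\Gamma_S,A)$ be the class such that
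$\langle x,z_S\rangle=\int_S h_S\,x\,x_{f_2}\cdots x_{f_r}$
for all $x\in H^3(\Gamma_S,A)$.
We set $\kappa_S=c(z_S)\in H_S[p^n]$.
\end{definition}

Thus $f(\kappa_S)=\int_S h_S\,x_f\,x_{f_2}\cdots x_{f_r}$ for every $f$.

\begin{proposition}\label{relations}
\begin{enumerate}
\item The class $\kappa_\emptyset$ has order $p^{n-a}$.
\item For $\fq\in S$ we have
$2\nu_\fq(\kappa_S)=\pm2\alpha_\fq(\kappa_{S\setminus\fq})$.
\item We have $2\alpha_\fq(\kappa_S)=0$ for $\fq\in S$,
and $2f_i(\kappa_S)=0$ for $2\le i\le r$.
\end{enumerate}
\end{proposition}

\begin{proof}
The class $x_{f_i}-y_i\in H^3(\Gamma_\emptyset,A)$ vanishes on integral cycles.
So it is killed by the exponent $p^b$ of $H_2(\Gamma_\emptyset,\Z)[p^\infty]$,
which is independent of $n$.
Hence $p^bz_\emptyset$ is the reduction of $\pm p^b[Y_\emptyset]\cap y_2\cdots y_r$, and
\[ p^b\kappa_\emptyset=\pm p^b\langle y_1\cdots y_r,[Y_\emptyset]\rangle\,e_1/p^n. \]
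For $n>a+b$, this and Lemma \ref{index} give (1).

Put $S'=S\setminus\fq$. We claim that
\begin{equation}\label{descent}
 \int_S(\theta j_{\nu_\fq})\,\omega=\pm2\int_{S'}\omega|_{\Gamma_{S'}}
 \qquad\text{for }\omega\in H^{3r+s-1}(\Gamma_S,M_{S'}).
\end{equation}
Let $Y'\subset Y_S$ be the part lying over the midpoints of the edges of $\cT_\fq$.
It has a neighborhood $Y'\times(0,1)$.
By Lemma \ref{tree} (2), $\pm\theta j_{\nu_\fq}$ is the Thom class of $Y'$
with a coefficient in $M_\fq$,
and this coefficient has value $-1$ on $P_e^+$ by \eqref{theta}.
So the left side of \eqref{descent} is, up to sign, the trace of $\omega$ on $Y'$.
By strong approximation $\Gamma_S$ is transitive on the edges of $\cT_\fq$,
and $Y'$ is a covering of $Y_{S'}$ of degree $N\fq+1$.
This degree is $2$ in $A$, which proves the claim.

Now put $\omega_0=h_{S'}x_{f_2}\cdots x_{f_r}$.
Lemma \ref{tree} (1), Proposition \ref{local} and \eqref{descent} give
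\[ 2\nu_\fq(\kappa_S)=\pm\int_S\theta(j_{\alpha_\fq}x_{\nu_\fq})\,\omega_0
  =\pm\int_S\theta(j_{\nu_\fq}x_{\alpha_\fq})\,\omega_0
  =\pm2\int_{S'}x_{\alpha_\fq}\omega_0 , \]
which is (2).
Part (3) follows from $j_{\alpha_\fq}x_{\alpha_\fq}=0$ and $2x_{f_i}^2=0$.
\end{proof}

\subsection{The wild kernel}\label{sect:wild}
Put $\epsilon=1$ if $\Delta$ is procyclic, which is always so for odd $p$,
and $\epsilon=2$ otherwise. Then
\begin{equation}\label{tatelemma}
 |H^1(\Delta,\Q_p/\Z_p(i))|\le\epsilon\qquad(i\ne0).
\end{equation}
Indeed, if $g$ generates $\Delta$, then $g-1$ is surjective on $\Q_p/\Z_p(i)$.
Otherwise $\Delta=\{\pm1\}\times\Delta_0$ with $\Delta_0$ procyclic,
and the group is $H^1$ of $\{\pm1\}$ with values in a cyclic group.

\begin{proposition}\label{bound}
We have $|WK_2(F)[p^\infty]|\le\epsilon^3p^a$.
\end{proposition}

\begin{proof}
Let $\Sha\subset H^1(U_\emptyset,\Z/p^m(-1))$ be the group of classes
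which are trivial at all places in $\Sigma$.
By Poitou-Tate duality, Review \ref{rev} (2) and the choice of $m$,
it is dual to $WK_2(F)[p^\infty]$.
It injects into $H^1(F,\Q_p/\Z_p(-1))$, because
$H^0(F,\Q_p/\Z_p(-1))/p^m$ injects into the same group for $F_\fl$.
By \eqref{tatelemma}, the restriction of $\Sha$ to $F_\infty$ has kernel of order
at most $\epsilon$.
Let $\eta_1,\dots,\eta_s$ be the elements of $\Sha$ outside this kernel.
Similarly, the kernel $I$ of $H\to\Hom(G_{F_\infty},\Q_p/\Z_p(2))$
has order at most $\epsilon$.

We choose distinct admissible primes $\fq_1,\dots,\fq_s$ inductively.
Write $\kappa_i=\kappa_{\{\fq_1,\dots,\fq_i\}}$,
and let $p^{b_i}$ be the order of $\kappa_i$ in $H/I$.
By Proposition \ref{relations} (1), we have $p^{b_0}\ge p^{n-a}/\epsilon$,
so $b_0\ge m+1\ge2$.
Suppose that $\fq_1,\dots,\fq_{i-1}$ are chosen and that $b_{i-1}\ge b_0$.
A group is not a union of two proper subgroups.
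So there is $g\in G_{F_\infty}$ such that $\eta_i(g)\ne0$
and $\kappa_{i-1}(g)$ has order $p^{b_{i-1}}$.
Take $\fq_i$ with Frobenius sufficiently close to $g$.
It is admissible, $\eta_i$ is non-trivial at $\fq_i$, and
\begin{equation}\label{orders}
 \alpha_{\fq_i}(\kappa_{i-1})\text{ and }\nu_{\fq_i}(\kappa_i)
 \text{ both have order }p^{b_{i-1}}
\end{equation}
by Proposition \ref{relations} (2).
As $F_\infty/F$ is unramified at $\fq_i$, it follows that $b_i\ge b_{i-1}$.

Put $S=\{\fq_1,\dots,\fq_s\}$, and let
$\partial:H_S\to\bigoplus_{\fq\in S}\mu_{p^\infty}(F_\fq)$ be the residue map.
It kills $I$, and is given by the $\nu_\fq$ on $H_S[p^n]$.
Let $J\subset H_S$ be generated by the classes
$\bar\kappa_i=p^{b_i-m}\kappa_i$ for $1\le i\le s$.
Then $p^mJ\subset I$.
So $\partial J$ lies in $\bigoplus_S\mu_{p^m}\cong(\Z/p^m)^s$,
and $[J:J[p^m]]\le\epsilon$.
The vectors $\partial\bar\kappa_i$ form a triangular matrix.
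By \eqref{orders}, its diagonal entries are $p^{b_i-b_{i-1}}$ up to units.
Hence the index of $\partial(J[p^m])$ in $\bigoplus_S\mu_{p^m}$ is at most
\[ \epsilon\,p^{b_s-b_0}\le\epsilon\,p^{n-b_0}\le\epsilon^2p^a. \]

Every element of $J[p^m]$ lifts to $H^1(U_S,\Z/p^m(2))$.
Local duality pairs $\bigoplus_S\mu_{p^m}$ perfectly with
the unramified part of $\bigoplus_S H^1(F_\fq,\Z/p^m(-1))$.
By the reciprocity law, the image of $\Sha$ in the latter group
is orthogonal to $\partial(J[p^m])$.
So this image has order at most $\epsilon^2p^a$.
By the choice of the $\fq_i$, it has order at least $|\Sha|/\epsilon$.
\end{proof}

\subsection{Elements of order $p$}
In this subsection we assume the following.
\begin{itemize}
\item[$(*)$] The prime $p$ is odd, $E=F(\mu_p)$ is quadratic over $F$,
and no prime of $F$ above $p$ splits in $E$.
\end{itemize}
We keep $S$, $\kappa_i$ and $b_i$ as in \S\ref{sect:wild}.
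Now $I=0$ and $b_0=n-a$, and $\Sha$ injects into its localizations at $S$.
The prime $\fl$ is inert in $E$, and the primes in $S$ split.
No place ramified in $D$ splits in $E$, so we may fix an embedding $E\subset D$.
Let $\gamma\in E$ be a primitive $p$-th root of unity.
Its centralizer in $G$ is the norm one torus $E^1$.

Let $B$ be the group of $S$-units of $E$ of norm one which are $\equiv1\bmod\fl$.
It is free of rank $r+s$.
Let $h$ be the number of orbits of $E^1(F)$ on the restricted product
$\prod'_v E^1(F_v)/E^1(F_v)_0$ over the finite places $v\notin S$.
Here $E^1(F_v)_0$ is the maximal compact subgroup,
except that at $\fl$ it is the maximal pro-$l$ subgroup.
For $b\in E^1(F)$, the Kummer class $(b)\otimes\gamma\in H^1(E,\F_p(2))$
descends to $F$. We write $[b]$ for its image in $H[p]$.
If $b$ is a root of unity, then $[b]\in I=0$.

\begin{lemma}\label{units}
The map $b\mapsto[b]$ gives $B/p\cong H_S[p]$, and $h$ is prime to $p$.
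\end{lemma}

\begin{proof}
The classes in $H^1(U_S,\F_p(-1))$ which are trivial on $\Sigma\cup S$ inject into $\Sha$,
and so they vanish.
By duality $H^2(U_S,\F_p(2))$ injects into
$\bigoplus_{v\in\Sigma\cup S}H^2(F_v,\F_p(2))$, which has dimension $s$ by $(*)$.
Therefore $\dim H_S[p]\le r+s$.
The map $H^1(U_S,\F_p(2))\to H_S[p]$ is surjective with kernel of dimension one.

By Kummer theory, $H^1(U_S,\F_p(2))$ is an extension of $\mathrm{Cl}^-[p]$
by $(\mathcal E/p)^-$.
Here $\mathcal E$ and $\mathrm{Cl}$ are the unit group and class group of $O_E[1/S]$;
the primes in $\Sigma$ do not affect the minus parts, since they do not split.
By the choice of $\fl$, the group $\mu_{p^\infty}(E)$ maps isomorphically
onto the $p$-part of $E^1(F_\fl)/E^1(F_\fl)_0$.
So $(\mathcal E/p)^-=B/p\oplus\mu_{p^\infty}(E)/p$ has dimension $r+s+1$,
and the $p$-part of $h$ is $|\mathrm{Cl}^-[p^\infty]|$.
Comparing dimensions proves both assertions.
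\end{proof}

Let $\bar\gamma$ be the image of $\gamma$ in $G(F_\fl)/G(F_\fl)_1$.
It generates a group $C$ of order $p$.
Let $\Gamma'\subset G(O_F[1/S])$ be the inverse image of $C$, so that $\Gamma'/\Gamma_S=C$.
Let $\Omega$ be the set of $\Gamma_S$-conjugacy classes of
elements $\gamma'\in\Gamma'$ of order $p$ with image $\bar\gamma$.
Such an element has the same reduced trace as $\gamma$, as one sees modulo $\fl$.
Hence $\gamma\mapsto\gamma'$ defines an embedding of $E$ in $D$.
It identifies the centralizer of $\gamma'$ in $\Gamma_S$
with a subgroup $B_{\gamma'}\subset B$ of finite index.

\begin{lemma}\label{count}
The integer $\sum_{\gamma'\in\Omega}[B:B_{\gamma'}]$ is prime to $p$.
\end{lemma}

\begin{proof}
By the Skolem-Noether theorem, the $G(F)$-classes of elements of $G(F)$
with the trace of $\gamma$ correspond to $\mathrm{Nrd}(D^*)/N(E^*)$.
At a finite place $v$ there is one local class if $v$ splits in $E$,
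and there are two otherwise.
By class field theory, a global class is the same as a family of local classes
which differs from that of $\gamma$ at a finite even number of places.

Fix a global class, with representative $\gamma'$.
By strong approximation, its part of $\Omega$ is the set of $E^1(F)$-orbits
on a restricted product $\prod'_{v\notin S}\mathcal F_v$ over the finite places.
If $D$ is split at $v$, then $\mathcal F_v$ is the set of
even vertices of the tree fixed by $\gamma'$.
If $v|p$ is ramified in $D$, it is a point.
Finally $\mathcal F_\fl$ is $G(F_\fl)/G(F_\fl)_1$ if $\gamma'$ maps to $\bar\gamma$,
and is empty otherwise.

Let $v\nmid p$.
Then $\mathcal F_v$ is non-empty for exactly one local class,
and for this class it is $E^1(F_v)/E^1(F_v)_0$.
Indeed, for $v\ne\fl$ the element $\gamma'$ generates the maximal order of $E_v$,
so its fixed set is an apartment or a single vertex.
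At $\fl$ the two local classes map to $\bar\gamma$ and $\bar\gamma^{-1}$.

Let $v|p$. We claim that $|\mathcal F_v|\equiv1\bmod p$ for both local classes.
We may assume that $D$ is split at $v$, and we put $q=Nv$.
The fixed set of $\gamma'$ is a ball around a vertex or around the midpoint of an edge.
It contains an edge, because $\gamma'$ is unipotent modulo $v$.
In the first case the successive spheres have $1,q+1,(q+1)q,\dots$ vertices,
of alternating parity.
In the second case they have $1,q,q^2,\dots$ vertices of each parity.
The claim follows.

If $F$ has $g$ primes above $p$, exactly $2^{g-1}$ global classes contribute.
Each contributes $h\prod_{v|p}|\mathcal F_v|\equiv h\bmod p$.
We conclude by Lemma \ref{units}.
\end{proof}

\begin{proposition}\label{primitive}
Let $f_1\in\Hom(H[p^n],A)$.
Suppose that the restrictions of $\alpha_{\fq_1},\dots,\alpha_{\fq_s},f_1,\dots,f_r$
form a basis of the dual of $H_S[p]$.
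Then $f_1(\kappa_S)$ is a unit of $A$.
\end{proposition}

\begin{proof}
We reduce all coefficients modulo $p$.
This replaces each functional by its restriction to $H[p]$,
with values in $p^{n-1}A=\F_p$.
Put $V_S=\bigotimes_S V_\fq$ and
\[ \omega=j_{\alpha_{\fq_1}}\cdots j_{\alpha_{\fq_s}}x_{f_1}\cdots x_{f_r}
   \in H^{3r+s}(\Gamma',V_S)=H_C^{3r+s}(Y_S,V_S). \]
Let $\tau$ be $\int_S$ composed with $\theta$ in each factor.
Then $\tau(\omega)=\pm2^sf_1(\kappa_S)\bmod p$, and we must show that $\tau(\omega)\ne0$.

Use a $C$-invariant triangulation having the fixed set $Y_S^C$ as a subcomplex.
Then $\tau$ is a $C$-equivariant map of complexes $C^*(Y_S,V_S)\to\F_p[-3r-s]$.
Since $H^0(C,\F_p)=\hat H^0(C,\F_p)$,
it factors on cohomology through the Tate cohomology $\hat H^{3r+s}_C(Y_S,V_S)$.
The cochains relative to the fixed set are free over $\F_p[C]$, so
\[ \hat H^*_C(Y_S,V_S)=\hat H^*_C(Y_S^C,V_S),\qquad
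   Y_S^C=\coprod_{\gamma'\in\Omega}Y_{\gamma'},\quad
   Y_{\gamma'}=B_{\gamma'}\backslash Z_S^{\gamma'}. \]
Here $Z_S^{\gamma'}$ is a product of $r$ geodesics and $s$ apartments.
Thus $Y_{\gamma'}$ is a compact torus of dimension $r+s$,
and its equivariant cohomology is the cohomology of $C\times B_{\gamma'}$.
Evaluation at the two fixed points of $\gamma'$ on each $\mathbb P^1(F_\fq)$
gives a surjection $\mathrm{ev}:V_S\to(\F_p^2)^{\otimes s}$.
Its kernel is free over $\F_p[C]$,
so it is an isomorphism on $\hat H_C^*(Y_{\gamma'},-)$.

We compute $\mathrm{ev}(\omega)$ on $C\times B_{\gamma'}\subset E^*$.
By definition, $\mathrm{ev}(j_{\alpha_\fq})$ is a unit times
the homomorphism $b\mapsto\alpha_\fq([b])\,(1,-1)$.
Over $E$, the standard representation of $E^1$ is the sum of a character and its inverse,
so $c_2=-c_1^2$.
The component of $c_1$ of bidegree $(1,1)$ is the Kummer map.
As $B_{\gamma'}$ is free, its component of bidegree $(2,0)$
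is a generator $t$ of $H^2(C,\F_p)$.
Hence $x_f$ restricts to a unit times $t\cup(b\mapsto f([b]))$.
All these homomorphisms vanish on $C$,
and by Lemma \ref{units} they form a basis of $\Hom(B,\F_p)$. Therefore
\[ \mathrm{ev}(\omega|_{Y_{\gamma'}})
   =u_1\,[B:B_{\gamma'}]\;t^r\,o_{\gamma'}\otimes(1,-1)^{\otimes s}, \]
where $u_1\in\F_p^*$ and $o_{\gamma'}$ is the orientation class of $Y_{\gamma'}$.

Choose a point of $Y_{\gamma'}$ over the interior of a product of edges $e_\fq$.
Near this point $Y_S$ is a manifold.
Let $\omega_{\gamma'}\in H_C^{3r+s}(Y_S,V_S)$ be the equivariant Thom class of the point,
with the $C$-invariant coefficient $\bigotimes_\fq\phi_\fq$,
where $\phi_\fq=\pm1$ on $P_{e_\fq}^\pm$.
By \eqref{theta} we have $\tau(\omega_{\gamma'})=2^s$.
The normal space to $Y_{\gamma'}$ at the point is a sum of $r$ planes,
each rotated non-trivially by $C$. Hence
\[ \mathrm{ev}(\omega_{\gamma'}|_{Y_{\gamma'}})
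   =u_2\;t^r\,o_{\gamma'}\otimes(1,-1)^{\otimes s} \]
with $u_2\in\F_p^*$, and $\omega_{\gamma'}$ vanishes on the other components.

Every $\gamma'$ is conjugate to $\gamma$ in $G(F_v)$, for $v$ complex or in $S$.
We use such conjugations to transport the orientation of $Z_S^{\gamma}$,
the order of the fixed ends, and the chosen point.
Then $u_1$ and $u_2$ do not depend on $\gamma'$.
It follows that $\omega=u_1u_2^{-1}\sum[B:B_{\gamma'}]\,\omega_{\gamma'}$ in Tate cohomology.
So $\tau(\omega)=2^su_1u_2^{-1}\sum[B:B_{\gamma'}]$,
which is non-zero by Lemma \ref{count}.
\end{proof}

\begin{corollary}\label{equality}
Under $(*)$, we have $|K_2(O_F)[p^\infty]|=p^a$.
\end{corollary}

\begin{proof}
Consider the non-zero elements $k_i=p^{b_i-1}\kappa_i\in H_S[p]$ for $0\le i\le s$.
By Proposition \ref{relations} (3), $k_i$ is killed by $f_2,\dots,f_r$
and by $\alpha_{\fq_j}$ for $j\le i$.
By \eqref{orders}, $\alpha_{\fq_{i+1}}(k_i)\ne0$ for $i<s$.
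So $k_0,\dots,k_s,e_2/p,\dots,e_r/p$ are linearly independent,
and by Lemma \ref{units} they form a basis of $H_S[p]$.
For the same reason
$\alpha_{\fq_1},\dots,\alpha_{\fq_s},f_2,\dots,f_r$ are independent on $H_S[p]$.
Complete them to a basis by some $f_1$.
Proposition \ref{primitive} shows that $b_s=n$, so $b_s-b_0=a$.

The classes $p^{b_i-m}\kappa_i$ for $0\le i\le s$, together with $e_2/p^m,\dots,e_r/p^m$,
span a free $\Z/p^m$-module of rank $r+s$.
This must be all of $H_S[p^m]$.
Hence $\partial(H_S[p^m])$ is the image of the triangular matrix of \S\ref{sect:wild}.
As $m>a$, its index in $\bigoplus_S\mu_{p^m}$ is exactly $p^a$.
By the localization sequence, the quotient embeds in
$H^2(U_\emptyset,\Z/p^m(2))$.
This group is $K_2(O_F)[p^\infty]$, since $p\nmid N\fl-1$.
So $|K_2(O_F)[p^\infty]|\ge p^a$.
By \eqref{moore} and $(*)$ we have $K_2(O_F)[p^\infty]=WK_2(F)[p^\infty]$,
and Proposition \ref{bound} gives the opposite inequality.
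\end{proof}

\subsection{Main results}\label{sect:main}

\begin{proof}[Proof of Theorem \ref{main1}]
If $F$ has a complex place,
apply Lemma \ref{index} and Proposition \ref{bound} for every $p$.
If $F$ is totally real, then $u(F)=1$ by \cite[Theorem 2.1]{chen},
and the assertion follows from \eqref{moore}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In (1), every field $F$ between $K$ and $L$ satisfies $(*)$.
If $F$ has a complex place, then $v_p(u(F))=0$ by Corollary \ref{equality}.
If $F$ is totally real, the same holds by \cite{wiles}.
Now apply Corollary \ref{artin}.

In (2), the torus $\Res^K_\Q T$ is isogenous to a product $T_1\times T_2$,
with $T_1$ split by a totally real field and $T_2$ split by an abelian field.
We have $u(F)=1$ for totally real $F$ by \cite[Theorem 2.1]{chen},
and for abelian $F$ by \cite[\S 2.1]{bgjry}.
Hence $u(T)=u(T_1)u(T_2)=1$ by Proposition \ref{intro:isog} and Corollary \ref{artin}.
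\end{proof}

\begin{remark}\label{missing}
Apart from the factor $8$, two things separate these results from Conjecture \ref{conj}.
First, the auxiliary primes of \S\ref{sect:wild} do not detect
the factor $d(F)$ coming from local roots of unity.
Second, Proposition \ref{primitive} needs an element of order $p$ in $G(F)$,
and there is none when $[F(\mu_p):F]>2$.
\end{remark}

\end{document}
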